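\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}[section]

\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPP}{\mathsf{PPP}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Divisor sums and the construction of large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the problem of finding a prime larger than a given bound belongs to Papadimitriou's class $\PPA$. The proof rests on a sign-reversing involution for an identity between two divisor sums. Its one deep analytic input is a zero-free half-plane for quadratic $L$-functions, which follows from the generalized Riemann hypothesis and has recently been obtained unconditionally.
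\end{abstract}

\subjclass[2020]{Primary 11Y16, 68Q15; Secondary 11A25, 11E16, 05A19.}

\keywords{Divisor sums, sign-reversing involutions, prime construction, total search problems, PPA}

\maketitle

\section{Introduction}

P.L. Chebyshev \cite{Ch} proved in 1852 that every interval $(N,2N]$ with $N\geq1$ contains a prime. Such a prime is easily found by random sampling, but no deterministic algorithm is known to find one in time polynomial in $\log N$. The same is true of the following less demanding task, which was the subject of the Polymath4 project \cite{TCH}.

\begin{quote}
\textsc{Large Prime}: given $k$ in unary, find a prime $p>2^k$ whose number of digits is bounded by a fixed polynomial in $k$.
\end{quote}

Problems whose solutions always exist and are easy to check are classified by the combinatorial principle that guarantees a solution. Among the classes introduced by Papadimitriou \cite{Pa}, $\PPP$ corresponds to the pigeonhole principle, and $\PPA$ to the fact that a finite graph has an even number of vertices of odd degree.

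Goldberg and Papadimitriou \cite{GP} list Chebyshev's theorem, together with factoring and Ramsey's theorem, among the sources of natural problems that escape this classification. Je\v{r}\'abek \cite{Je} showed that factoring is in $\PPA$ under the generalized Riemann hypothesis (GRH). Less has been known about constructing primes. Korten \cite{Ko}, adapting an argument of Paris, Wilkie and Woods \cite{PWW}, reduced the problem to a weak pigeonhole problem in which the maps may call a factoring oracle. Ghentiyala and Li \cite{GL} then placed it, under GRH, in the oracle class $\PPP^{\PPP}$. To our knowledge, no version of the problem has been placed in any of the standard classes, even under GRH. We prove that
$$\textsc{Large Prime}\in\PPA.$$

The proof needs a half-plane $\Re s>1-\delta$, with $\delta>0$ fixed, in which no quadratic Dirichlet $L$-function vanishes. The recent preprint \cite{OA} provides one with $\delta=1/8$, and the prime that we find then has $O(k^8)$ digits. Under GRH our proof is independent of \cite{OA}, and the prime has $O(k^2)$ digits. The oracle reductions in \cite{GL,Ko} give primes with $O(k)$ digits. We do not decide whether that sharper problem, or Chebyshev's own, is in $\PPA$.

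Section 2 fixes notation and records the results that we quote. In Section 3 we give a bijective proof of an identity of the shape
$$\sum_{\substack{z^2+de=n\\ 0<d<e}}\eps(d,e)=\sum_{\substack{z^2+de=4n\\ 0<d<e,\ 4\mid d+e}}\eps(d,e),$$
where the sign $\eps(d,e)$ depends on $d$ and $e$ modulo $3$. The method goes back to Liouville and is familiar from the proofs of the two squares theorem by Heath-Brown \cite{HB} and Zagier \cite{Za}.

In Section 4 we read the identity modulo $4$. For a suitable $n$ divisible exactly once by each small odd prime, this produces a solution of
$$4n=z^2+py^2,\qquad p\text{ prime}.$$
Primes enter because a nonsquare with an odd number of factorizations $de$, $d<e$, is a prime times a square. Divisor counts modulo $4$ are used to detect primes in \cite{TCH}, and Keith \cite{Ke} studies the parity of the number of representations by $z^2+py^2$ in connection with partitions having two part sizes. The point of our choice of $n$ is that a solution must exist, while $-p$ is a square modulo every small prime. In Section 5 we show that this forces $p$ to be large, and we complete the reduction.

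\section{Background and notation}

Integers are written in binary unless we say otherwise. The word \emph{efficiently} means in deterministic time polynomial in the length of the input. Primality can be decided efficiently \cite{AKS}. We write $(\frac{\cdot}{\cdot})$ for the Kronecker symbol.

A \emph{search problem} is given by an efficient test which tells whether a string is a solution for a given input, solutions being of polynomially bounded length. It is \emph{total} if every input has a solution. One problem \emph{reduces} to another if each input of the first can be efficiently turned into an input of the second, in such a way that any solution of the latter can be efficiently turned into a solution of the former.

The class $\PPA$ consists of the total search problems that reduce to the following one. We are given a Boolean circuit listing the neighbours of each vertex in an undirected graph on $\{0,1\}^r$ with all degrees at most two, together with a vertex of degree one. We must find another vertex of degree one. We use the definition in this form.

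\begin{lemma}\label{twoinv}
Suppose that each input determines a set $\mathcal Y$ of strings of polynomially bounded length, two involutions $\sigma,\tau$ of $\mathcal Y$, and an element $y_0\in\mathcal Y$. Suppose that membership in $\mathcal Y$, the maps $\sigma,\tau$ and the element $y_0$ are efficiently computable. If $\sigma$ has no fixed point and $\tau(y_0)=y_0$, then $\tau$ has another fixed point, and the problem of finding one is in $\PPA$.
\end{lemma}

\begin{proof}
Leave isolated the strings outside $\mathcal Y$ and the elements $y$ with $\sigma(y)=\tau(y)$. Join every other $y$ to $\sigma(y)$, and also to $\tau(y)$ if $\tau(y)\neq y$. This defines an undirected graph with all degrees at most two. Its vertices of degree one are exactly the fixed points of $\tau$.
\end{proof}

We quote three facts about $\PPA$. The first is the completeness of the problem \textsc{Lonely} of Beame, Cook, Edmonds, Impagliazzo and Pitassi \cite{BCEIP}. The second is due to Buss and Johnson \cite{BJ}, and the third to Je\v{r}\'abek \cite{Je}. All three are unconditional.

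\begin{theorem}\label{known}
\leavevmode
\begin{enumerate}
\item[(a)] Fix a problem in $\PPA$. From an input $I$ one can efficiently compute a polynomially bounded integer $r\geq1$ and a circuit for an involution of $\{1,2,\dots,2^r-1\}$, such that a solution for $I$ can be efficiently computed from $I$ and any fixed point of the involution.
\item[(b)] Suppose that a total search problem can be solved efficiently with adaptive calls to a problem in $\PPA$, whichever valid answers the calls return. Then it is in $\PPA$.
\item[(c)] The following problem is in $\PPA$: given an odd $m>0$ and an integer $h$ with $(\frac hm)=1$, find a nontrivial divisor of $m$ or a square root of $h$ modulo $m$.
\end{enumerate}
\end{theorem}

Finally, for an integer $A\geq2$ consider the statement
\begin{equation}\label{HA}
L(s,\chi)\neq0\quad\text{for }\Re s>1-\tfrac1A\text{ and every primitive quadratic character }\chi. \tag{$\mathrm H_A$}
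\end{equation}
GRH implies $(\mathrm H_2)$. The main theorem of the preprint \cite{OA} states that no Dirichlet $L$-function vanishes in $\Re s>7/8$, and so it gives $(\mathrm H_8)$. No statement of this kind is used before Section 5.

\section{Two divisor sums}\label{S3}

Throughout this section $n$ is a positive integer divisible by $15$, but not by $9$ or $25$. We start with a congruence condition.

\begin{lemma}\label{genus}
Let $\ell$ be an odd prime dividing $n$ exactly once. If $4n=z^2+gy^2$ with integers $g,y,z$, then $(\frac{-g}{\ell})\neq-1$. In particular, there is no such representation with $g\in\{1,2,3\}$.
\end{lemma}

\begin{proof}
If $\ell\mid y$, then $\ell\mid z$ and $\ell^2\mid 4n$, which is false. Hence $-g\equiv(z/y)^2\pmod\ell$. For the last claim, note that $(\frac{-1}3)=(\frac{-2}5)=(\frac{-3}5)=-1$.
\end{proof}

Consider the two disjoint finite sets
\begin{align*}
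\mathcal L&:=\{(z,d,e)\in\mathbb Z^3:\ z^2+de=n,\ 0<d<e\},\\
\mathcal R&:=\{(z,d,e)\in\mathbb Z^3:\ z^2+de=4n,\ 0<d<e,\ 4\mid d+e\},
\end{align*}
and put $\mathcal S:=\mathcal L\cup\mathcal R$. Let $(z,d,e)\in\mathcal S$. Since $9\nmid n$, the numbers $d$ and $e$ are not both divisible by $3$. If neither is, then $de\equiv-z^2\equiv-1$, and so $d\equiv-e\pmod3$. We may therefore define $\eps(d,e)\in\{1,-1\}$ by
$$\eps(d,e)\equiv\begin{cases}\phantom{-}d\pmod 3&\text{if }3\nmid d,\\ -e\pmod3&\text{if }3\nmid e.\end{cases}$$
The \emph{sign} of $\xi=(z,d,e)$ is
$$\sgn\xi:=\begin{cases}\phantom{-}\eps(d,e)&\text{if }\xi\in\mathcal L,\\ -\eps(d,e)&\text{if }\xi\in\mathcal R.\end{cases}$$

\begin{theorem}\label{identity}
We have
$$\sum_{(z,d,e)\in\mathcal L}\eps(d,e)=\sum_{(z,d,e)\in\mathcal R}\eps(d,e).$$
More precisely, there is a sign-reversing involution $\alpha$ of $\mathcal S$ which is computable in time polynomial in $\log n$.
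\end{theorem}

For the proof we parametrize $\mathcal S$ by quadratic forms. By Lemma \ref{genus}, no triple in $\mathcal R$ has $e=3d$. Thus $\mathcal S$ is the disjoint union of
$$\mathcal S_1:=\mathcal L,\qquad \mathcal S_2:=\{(z,d,e)\in\mathcal R: e<3d\},\qquad \mathcal S_3:=\{(z,d,e)\in\mathcal R: e>3d\}.$$
Let $\mathcal F$ be the set of forms $Q(X,Y)=aX^2+2bXY+cY^2$ with $a,b,c\in\mathbb Z$ and $b^2-ac=n$. For $Q\in\mathcal F$ write
$$u=a,\qquad v=a+c,\qquad w=a+b+c,$$
and define three triples, each linear in $Q$:
\begin{alignat*}{2}
\Phi_1(Q)&:=\bigl(b,\ Q(1,0),\ -Q(0,1)\bigr)&&=(b,\ u,\ u-v),\\
\Phi_2(Q)&:=\bigl(a-c,\ Q(1,1),\ -Q(1,-1)\bigr)&&=(a-c,\ 2w-v,\ 2w-3v),\\
\Phi_3(Q)&:=\bigl(a+2b,\ Q(1,0),\ -Q(1,2)\bigr)&&=(a+2b,\ u,\ 3u-4w).
\end{alignat*}

\begin{lemma}\label{param}
For $Q\in\mathcal F$, none of $u,v,w$ is zero. The maps above restrict to bijections
\begin{align*}
\Phi_1&:\{Q\in\mathcal F: u>0>v\}\longrightarrow\mathcal S_1,\\
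\Phi_2&:\{Q\in\mathcal F: w>0>v\}\longrightarrow\mathcal S_2,\\
\Phi_3&:\{Q\in\mathcal F: u>0>w\}\longrightarrow\mathcal S_3.
\end{align*}
\end{lemma}

\begin{proof}
Expanding, we find
\begin{align}
b^2-ac&=b^2+u(u-v),\label{e1}\\
4(b^2-ac)&=(a-c)^2+(2w-v)(2w-3v),\label{e2}\\
4(b^2-ac)&=(a+2b)^2+u(3u-4w).\label{e3}
\end{align}
If $u=0$ or $v=0$, then \eqref{e1} makes $n$ a sum of two squares. If $w=0$, then \eqref{e3} gives $4n=(a+2b)^2+3u^2$. Lemma \ref{genus} excludes both.

The map $\Phi_1(Q)=(b,a,-c)$ is a bijection from $\mathcal F$ onto the integer solutions of $z^2+de=n$. The condition $0<d<e$ becomes $u>0>v$.

For $\Phi_2(Q)=(z,d,e)$ we have
$$d+e=4b,\qquad d-e=2(a+c),\qquad z=a-c.$$
Conversely, suppose that $z^2+de=4n$ and $4\mid d+e$. Then $b=(d+e)/4$ and $v=(d-e)/2$ are integers, and $z^2=4n-4b^2+v^2$ shows that $z\equiv v\pmod2$. Hence $a=(v+z)/2$ and $c=(v-z)/2$ are integers. By \eqref{e2}, $\Phi_2$ is therefore a bijection from $\mathcal F$ onto the integer solutions of $z^2+de=4n$ with $4\mid d+e$. Since $e-d=-2v$ and $3d-e=4w$, the condition $d<e<3d$, which implies $d>0$, becomes $w>0>v$.

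For $\Phi_3(Q)=(z,d,e)$ we have
$$d=a,\qquad z=a+2b,\qquad d+e=-4(b+c).$$
If $z^2+de=4n$ and $4\mid d+e$, then $z^2\equiv d^2\pmod4$, so these equations determine integers $a,b,c$. By \eqref{e3}, $\Phi_3$ is a bijection from $\mathcal F$ onto the same set of solutions. Since $e-3d=-4w$, the condition $0<3d<e$ becomes $u>0>w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{identity}]
Sort the forms $Q\in\mathcal F$ by the signs of $(u,v,w)$. By Lemma \ref{param}, every element of $\mathcal S$ occurs exactly once in the right column of the following table, and the four remaining sign patterns contribute nothing.
$$\begin{array}{c|c}
\text{signs of }(u,v,w)&\text{elements of }\mathcal S\\ \hline
(+,-,+)&\Phi_1(Q),\ \Phi_2(Q)\\
(+,-,-)&\Phi_1(Q),\ \Phi_3(Q)\\
(+,+,-)&\Phi_3(Q)\\
(-,-,+)&\Phi_2(Q)
\end{array}$$
For $Q$ in either of the first two rows, let $\alpha$ exchange the two triples listed. The map $Q\mapsto-Q$ exchanges the last two rows. For $Q$ in the third row, let $\alpha$ exchange $\Phi_3(Q)$ and $\Phi_2(-Q)$. This is an involution of $\mathcal S$, and it is evaluated with a bounded number of linear operations and comparisons.

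It remains to compare signs. Modulo $3$, a form $Q\in\mathcal F$ has determinant zero, and it is not the zero form because $9\nmid n$. So it is congruent to $s(Q)$ times the square of a nonzero linear form, for a unique $s(Q)\in\{1,-1\}$. Every value of $Q$ prime to $3$ is congruent to $s(Q)$, and $s(-Q)=-s(Q)$. If $\Phi_i(Q)=(z,d,e)\in\mathcal S$, then $d$ and $-e$ are values of $Q$, whence $\eps(d,e)=s(Q)$.

In the first two rows, $\alpha$ thus exchanges an element of $\mathcal L$ and an element of $\mathcal R$ with the same $\eps$. In the last two rows it exchanges elements of $\mathcal R$ with opposite $\eps$. Hence $\alpha$ reverses signs, and $\sum_{\xi\in\mathcal S}\sgn\xi=0$.
\end{proof}

\begin{example}
For $n=15$ both sums equal $4$. The three kinds of exchange are illustrated by
$$(3,2,3)\leftrightarrow(5,5,7),\qquad(0,1,15)\leftrightarrow(1,1,59),\qquad(-7,1,11)\leftrightarrow(0,6,10).$$
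\end{example}

\begin{remark}
The signs of $u,v,w$ tell on which side of the geodesic $a|\omega|^2+2b\,\Re\omega+c=0$ the points $\infty$, $i$ and $e^{\pi i/3}$ lie. The involution expresses the fact that a geodesic which enters the triangle with these vertices also leaves it.
\end{remark}

\section{A related representation theorem}\label{S4}

Let $M$ be an odd squarefree positive multiple of $15$. Let $2^j$ be the power of $2$ with $M/2<2^j<M$, and put
$$n:=2^jM.$$
Section \ref{S3} applies to this $n$. Moreover, $n$ is even and
\begin{equation}\label{size}
M/3<\sqrt n<M.
\end{equation}

\begin{theorem}\label{rep}
There are positive integers $y,z$ and a prime $p$ such that
$$4n=z^2+py^2.$$
Every such prime satisfies $p<4M^2$, and $(\frac{-p}{\ell})\neq-1$ for all primes $\ell\mid M$.
\end{theorem}

The second sentence follows from \eqref{size} and Lemma \ref{genus}. For the first we need three lemmas.

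Let $\ell$ be an odd prime and $\xi=(z,d,e)\in\mathcal S$. Write $d=\ell^{\mu}d_0$ and $e=\ell^{\nu}e_0$ with $\ell\nmid d_0e_0$. Define $\pi_\ell(\xi):=(z,d',e')$, where $d',e'$ are the numbers $\ell^{\nu}d_0$ and $\ell^{\mu}e_0$ arranged in increasing order.

\begin{lemma}\label{swap}
The map $\pi_\ell$ is an involution of $\mathcal S$ which preserves $z$, the product $de$, and each of $\mathcal L$ and $\mathcal R$. If $\ell$ and some other prime both divide $de$ to an odd power, then $\pi_\ell(\xi)\neq\xi$.
\end{lemma}

\begin{proof}
We have $d'e'=de$. This is not a square, by Lemma \ref{genus}, so $d'<e'$. Since $\ell^2\equiv1\pmod4$,
$$d'+e'\equiv\ell^{\mu+\nu}(d+e)\pmod4.$$
Thus $\pi_\ell$ preserves $\mathcal L$ and $\mathcal R$, and it is clearly an involution. If $\mu+\nu$ is odd, then $\ell^\nu d_0\neq d$. If another prime divides $de$ to an odd power, then $d_0\neq e_0$, and so $\ell^\nu d_0\neq e$.
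\end{proof}

Next we define a second involution $\beta$ of $\mathcal S$. The triples are of three kinds.

\begin{enumerate}
\item[(i)] If $z\neq0$, let $\beta$ exchange $(z,d,e)$ and $(-z,d,e)$.
\item[(ii)] If $(0,d,e)\in\mathcal L$ with $d$ and $e$ both even, let $\beta$ exchange it with $(0,2d,2e)\in\mathcal R$. Every triple $(0,D,E)\in\mathcal R$ arises in this way. Indeed, $DE=4n$ and $4\mid D+E$ force $D=2d$ and $E=2e$ with $de=n$ and $d+e$ even. Since $n$ is even, both $d$ and $e$ are even.
\item[(iii)] The remaining triples are the $(0,d,e)\in\mathcal L$ in which one of $d,e$ is odd. That entry is a divisor $t$ of $M$, and we denote the triple by $\xi_t$. Let $\beta$ exchange $\xi_t$ and $\xi_{5t}$ for every $t\mid M/5$.
\end{enumerate}

The involution $\beta$ has no fixed point. We call an orbit $\{\xi,\beta\xi\}$ a \emph{twin} if its two elements have the same sign.

\begin{lemma}\label{twins}
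All orbits of kinds \textup{(i)} and \textup{(ii)} are twins. The only twin of kind \textup{(iii)} is
$$T_0:=\{\xi_{M/5},\xi_M\}.$$
\end{lemma}

\begin{proof}
For kind (i), the sign does not change when $z$ is negated. For kind (ii), we have $\eps(2d,2e)=-\eps(d,e)$, and one triple is in $\mathcal L$ while the other is in $\mathcal R$.

Now let $t\mid M$. If $t\neq M$, then $t\leq M/3$, so $\xi_t=(0,t,n/t)$ by \eqref{size}. For $t\mid M/5$ with $t\neq M/5$, the passage from $\xi_t$ to $\xi_{5t}$ therefore multiplies $d$ by $5$ and divides $e$ by $5$. As $5\equiv-1\pmod3$, it reverses the sign. On the other hand,
$$\xi_{M/5}=(0,\ M/5,\ 5\cdot2^j),\qquad \xi_M=(0,\ 2^j,\ M).$$
Their signs are congruent modulo $3$ to $-5\cdot2^j$ and to $2^j$, so they are equal.
\end{proof}

Let $\mathcal T$ be the set of twins. For a twin $T=\{(\pm z,d,e)\}$ of kind (i), put $m(T):=de$. By Lemma \ref{genus}, $m(T)$ is neither a square nor twice a square. Hence there is a largest prime $\ell(T)$ dividing $m(T)$ to an odd power, and it is odd. Define
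$$\gamma(T):=\begin{cases}\pi_{\ell(T)}(T)&\text{if $T$ is of kind (i)},\\ \pi_5(T)&\text{if $T$ is of kind (ii)},\\ T_0&\text{if }T=T_0,\end{cases}$$
where $\pi_\ell$ is applied to both elements of the twin.

\begin{lemma}\label{gamma}
The map $\gamma$ is an involution of $\mathcal T$. It preserves kinds, and on twins of kind \textup{(i)} it preserves $m(T)$. A fixed point $T\neq T_0$ is of kind \textup{(i)} and has $m(T)=py^2$ with $p=\ell(T)$. It yields a representation as in Theorem \ref{rep}.
\end{lemma}

\begin{proof}
For odd $\ell$, the map $\pi_\ell$ commutes with negating $z$ and with doubling $d$ and $e$. It also preserves $de$, and the property that $d$ and $e$ are both even. This proves the first two sentences.

A twin of kind (ii) contains just one element of $\mathcal L$. That element is moved by $\pi_5$, by Lemma \ref{swap}, because $3$ and $5$ divide $n$ exactly once. So no twin of kind (ii) is fixed.

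Suppose that $T=\{(\pm z,d,e)\}$, with $z>0$, is fixed. Then $\pi_{\ell(T)}$ fixes $(z,d,e)$. By Lemma \ref{swap}, $p=\ell(T)$ is the only prime dividing $de$ to an odd power, so $de=py^2$ with $y>0$. If the triple is in $\mathcal R$, then $4n=z^2+py^2$. If it is in $\mathcal L$, then $4n=(2z)^2+p(2y)^2$.
\end{proof}

\begin{proof}[First proof of Theorem \ref{rep}]
By Theorem \ref{identity}, the signs of the elements of $\mathcal S$ add up to zero. A twin contributes $\pm2$ to this sum, and every other orbit of $\beta$ contributes $0$. So the number of twins is even, and $\gamma$ has an even number of fixed points. One of them is $T_0$. Apply Lemma \ref{gamma} to another.
\end{proof}

This argument divides a count by two, and so it does not yet describe a graph. We remove the division by passing to pairs. The device is a standard one for counting modulo $4$; see Beigel and Gill \cite{BG}, and \cite{GKSZ,Ho} for its use in search problems.

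\begin{proof}[Second proof of Theorem \ref{rep}]
Let $\mathcal Y$ be the set of two-element subsets $\{\xi,\eta\}$ of $\mathcal S$ with $\sgn\xi=\sgn\eta$. Note that $\mathcal T\subseteq\mathcal Y$. The involution
$$\sigma\{\xi,\eta\}:=\{\alpha\xi,\alpha\eta\}$$
of $\mathcal Y$ reverses the common sign, so it has no fixed point.

Say that $\xi$ is \emph{twinned} if $\sgn\beta\xi=\sgn\xi$. This property is invariant under $\beta$. Put
$$\tau_0\{\xi,\eta\}:=\begin{cases}\{\beta\xi,\eta\}&\text{if $\xi$ is twinned and $\eta$ is not},\\ \{\beta\xi,\beta\eta\}&\text{if both are twinned or neither is}.\end{cases}$$
In each case the result consists of two distinct elements of equal sign, so $\tau_0$ is an involution of $\mathcal Y$. If exactly one element is twinned, the pair is moved because $\beta$ has no fixed point. If neither is twinned, the pair is moved because its sign changes. If both are twinned, the pair is fixed exactly when $\eta=\beta\xi$. Hence the set of fixed points of $\tau_0$ is $\mathcal T$.

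Let $\tau$ be the involution equal to $\tau_0$ on $\mathcal Y\setminus\mathcal T$ and to $\gamma$ on $\mathcal T$. Its fixed points are those of $\gamma$. The path which starts at $T_0$ and applies $\sigma$ and $\tau$ alternately ends at another fixed point of $\tau$, and Lemma \ref{gamma} applies.
\end{proof}

\begin{remark}
The factorizations counted in $\mathcal L$ and $\mathcal R$ correspond to the ambiguous reduced forms of discriminants $4z^2-4n$ and $z^2-4n$. The parity statement in the first proof is thus closely related to the Kronecker--Hurwitz class number relation, of which Popa and Zagier \cite{PZ} have given a combinatorial refinement. We do not use that relation.
\end{remark}

\section{The large prime problem and related questions}

We come to the main result.

\begin{theorem}\label{main}
Let $A\geq2$ be an integer for which \eqref{HA} holds. There is an integer $c$ such that the following problem is in $\PPA$: given $k\geq1$ in unary, find a prime $p$ with
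$$2^k<p<2^{ck^A}.$$
\end{theorem}

The proof uses three more lemmas. The first is Ankeny's bound \cite{An} in its well-known form for a general half-plane; compare \cite[Chapter 9]{Mo}. We include a proof, using a weight of the kind employed by Bach \cite{Ba}.

\begin{lemma}\label{nonres}
Assume \eqref{HA}. There is an integer $C\geq1$ such that every real nonprincipal character $\chi$ modulo $q$ has $\chi(\ell)=-1$ for some prime $\ell\leq C(\log q)^A$.
\end{lemma}

\begin{proof}
Let $\chi^*$ be the primitive character inducing $\chi$. Put $f(t)=t\log(1/t)$ for $0<t\leq1$. For $x\geq2$, Mellin inversion gives
$$\Sigma:=\sum_{m\leq x}\chi^*(m)\Lambda(m)f(m/x)=-\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\frac{L'}{L}(s,\chi^*)\frac{x^s}{(s+1)^2}\,ds.$$
We move the line of integration to $\Re s=-1/2$, using the standard estimates of \cite[Chapters 16 and 19]{Da}. On that line $L'/L(s,\chi^*)\ll\log(q(|s|+2))$. Also, there are $O(\log(q(|t|+2)))$ zeros $\rho$ with $\Re\rho\geq0$ and $|\Im\rho-t|\leq1$. By \eqref{HA},
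\begin{equation}\label{upper}
\Sigma=-\sum_{\Re\rho\geq0}\frac{x^\rho}{(\rho+1)^2}+O(\log q)\ll x^{1-1/A}\log q.
\end{equation}

Suppose that $\chi(\ell)\neq-1$ for all primes $\ell\leq x$. Then $\chi^*(m)=1$ for every prime power $m\leq x$ coprime to $q$. Since $f(t)\leq\sqrt t$, the sum of $\Lambda(m)f(m/x)$ over the powers $m\leq x$ of a single prime $\ell$ is $O(\log\ell)$. The primes dividing $q$ therefore contribute $O(\log q)$ in all, and the prime number theorem gives
$$\Sigma=\sum_{m\leq x}\Lambda(m)f(m/x)+O(\log q)=\left(\tfrac14+o(1)\right)x+O(\log q),$$
where $o(1)$ tends to zero as $x\to\infty$, independently of $q$. Comparison with \eqref{upper} yields $x\ll_A(\log q)^A$.
\end{proof}

The next lemma is Je\v{r}\'abek's derandomization \cite{Je}, with \eqref{HA} in place of GRH.

\begin{lemma}\label{factor}
Assume \eqref{HA}. Then the problem of finding the complete prime factorization of a positive integer is in $\PPA$.
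\end{lemma}

\begin{proof}
This is a total search problem, because primality is efficiently decidable. Even numbers and perfect powers can be split efficiently, and fewer than $\log_2 N$ splittings factor an integer $N\geq2$ completely. By Theorem \ref{known}(b), it is enough to split an odd composite $m$ which is not a perfect power, using calls to the problem of Theorem \ref{known}(c).

As $m$ is not a square, $\chi_1=(\frac{\cdot}m)$ is a nonprincipal character modulo $m$. The Legendre symbols of the prime divisors of $m$ induce distinct nonprincipal characters modulo $m$, and there are at least two of them. Let $\chi_2$ be one that differs from $\chi_1$. Put $B=C\lceil\log_2m\rceil^A$. By Lemma \ref{nonres}, there are primes $\ell_1,\ell_2\leq B$, not dividing $m$, with
$$\chi_2(\ell_1)=-1,\qquad \chi_1(\ell_2)\chi_2(\ell_2)=-1.$$
Take $h=\ell_1$ if $\chi_1(\ell_1)=1$. Otherwise take $h=\ell_2$ if $\chi_1(\ell_2)=1$, and $h=\ell_1\ell_2$ in the remaining case. In each case $\chi_1(h)=1$ and $\chi_2(h)=-1$, so $h$ has no square root modulo $m$.

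We call the problem of Theorem \ref{known}(c) for every $1\leq h\leq B^2$ with $(\frac hm)=1$. At least one call returns a nontrivial divisor of $m$.
\end{proof}

The only step along the path of Section \ref{S4} that is not visibly efficient is the computation of $\ell(T)$. The next lemma disposes of it. It is a simple instance of the theorem of Ghentiyala and Li \cite{GL} that calls to $\PPA$ can be removed from the circuits of a $\PPA$ problem. We prove directly what we need.

\begin{lemma}\label{compose}
Suppose that complete factorization is in $\PPA$. Then so is the following problem: given a list of distinct odd primes that includes $3$ and $5$, with product $M$, find $p,y,z$ as in Theorem \ref{rep}.
\end{lemma}

\begin{proof}
By Theorem \ref{known}(a), to each $m\geq1$ we can efficiently attach an integer $r(m)$ and an involution $\kappa_m$ of $\{1,\dots,2^{r(m)}-1\}$, any fixed point of which yields the factorization of $m$.

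Take $\mathcal Y,\sigma,\tau$ from the second proof of Theorem \ref{rep}. Membership in $\mathcal S$, the sign, and the maps $\alpha$, $\beta$ and $\pi_5$ are efficiently computable. Hence so are membership in $\mathcal Y$, the map $\sigma$, the element $T_0$, and the map $\tau$ away from the twins of kind (i). Those twins can be efficiently recognized.

Enlarge $\mathcal Y$ to a set $\mathcal Y'$ by replacing each twin $T$ of kind (i) with the elements
$$(T,i),\qquad1\leq i\leq2^{r(m(T))}-1.$$
We identify $(T,1)$ with $T$. Extend $\sigma$ to $\sigma'$ by exchanging $(T,2i)$ and $(T,2i+1)$ for $1\leq i<2^{r(m(T))-1}$. Then $\sigma'$ is an involution of $\mathcal Y'$ without fixed points. Writing $m=m(T)$, put
$$\tau'(T,i):=\begin{cases}(T,\kappa_m(i))&\text{if }\kappa_m(i)\neq i,\\ (\gamma(T),i)&\text{if }\kappa_m(i)=i,\end{cases}$$
and let $\tau'=\tau$ on the rest of $\mathcal Y'$. Since $m(\gamma(T))=m(T)$, the map $\tau'$ is a well-defined involution. It is efficiently computable, because $\gamma(T)$ is needed only when $\kappa_m(i)=i$, and then the factorization of $m$ can be read off from $i$.

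We have $\tau'(T_0)=T_0$. By Lemma \ref{twoinv}, finding another fixed point of $\tau'$ is in $\PPA$. By Lemma \ref{gamma}, any other fixed point has the form $(T,i)$ with $\gamma(T)=T$ and $\kappa_m(i)=i$. From $i$ we compute the factorization $m(T)=py^2$, and Lemma \ref{gamma} gives the required representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be as in Lemma \ref{nonres}. Given $k$, put $B=C(k+2)^A$ and list the odd primes up to $B$. This can be done efficiently, and the list includes $3$ and $5$ because $B\geq9$. Let $M$ be the product of these primes. By Lemmas \ref{factor} and \ref{compose}, it suffices to show that every prime $p$ as in Theorem \ref{rep} lies in the required range.

The product of the primes up to $B$ is less than $4^B$. Hence
$$p<4M^2<2^{4B+2}\leq2^{ck^A},\qquad c:=4\cdot3^AC+2.$$

Suppose that $p\leq2^k$. The Kronecker symbol $(\frac{-4p}{\cdot})$ is a real nonprincipal character modulo $4p$, and $\log 4p<k+2$. By Lemma \ref{nonres}, it takes the value $-1$ at some prime $\ell\leq B$. This prime is odd, so $\ell\mid M$ and $(\frac{-p}{\ell})=-1$. This contradicts Theorem \ref{rep}. Therefore $p>2^k$.
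\end{proof}

Inserting the zero-free half-plane of \cite{OA}, we obtain the result announced in the introduction.

\begin{corollary}\label{cor}
\textsc{Large Prime} is in $\PPA$, with an output of $O(k^8)$ digits. Under GRH the same holds with $O(k^2)$ digits.
\end{corollary}

\begin{remark}
It follows that \textsc{Large Prime} reduces to every $\PPA$-complete problem. For example, by \cite{FG}, a deterministic polynomial-time algorithm for splitting a necklace between two thieves would give one for constructing large primes.
\end{remark}

Our argument controls $p$ from below only through the conditions $(\frac{-p}\ell)\neq-1$. It leaves two questions open.

\begin{question}
Is the problem of finding a prime between $2^k$ and $2^{ck}$ in $\PPA$ for some constant $c$? Is the problem of finding a prime in $(N,2N]$?
\end{question}

\begin{question}
Given distinct odd primes $\ell_1,\dots,\ell_t$ and signs $\eps_1,\dots,\eps_t$, is the problem of finding a prime $p$ of polynomial length with $(\frac p{\ell_i})=\eps_i$ for all $i$ in $\PPA$?
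\end{question}

\end{document}
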